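\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defa}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\Pg}{\mathbb{P}_g}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}

\title[Twists and tangles]{A twisting argument for the optimal spectral gap\\ with exponentially small error}
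\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, outside a set of Weil--Petersson probability $e^{-cg}$, all positive eigenvalues below $1/4-\eps$ of a closed hyperbolic surface of genus $g$ come from a \emph{tangle}, a subsurface with small area and short boundary. It follows that $k$ such eigenvalues occur with probability at most $(Ck/g)^k$, uniformly in $k$, and that tangles remain the only obstruction to the optimal gap after any change of measure of relative entropy $o(g)$. The proof compares a surface with its image under one Fenchel--Nielsen twist along a multicurve of length proportional to $g$. It uses neither the trace formula nor expansions in powers of $1/g$, and it contains a new proof of the spectral gap theorem of Anantharaman and Monk.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed hyperbolic surface of genus $g$, sampled from the Weil--Petersson probability measure $\Pg$ on the moduli space $\cM_g$, and let $0<\lambda_1(X)\leq\lambda_2(X)\leq\dots$ be the positive eigenvalues of its Laplacian. For large $g$, the gap $\lambda_1(X)$ is typically close to the optimal value $1/4$. Exceptions occur with probability at least a power of $1/g$, because a short curve may cut off a small piece of $X$. The purpose of this article is to show that every cause of small eigenvalues other than small pieces is exponentially unlikely.

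\subsection{History of the spectral gap problem}

The first uniform lower bound on $\lambda_1$ in this model is due to Mirzakhani \cite{Mir13}. Wu--Xue \cite{WX} and Lipnowski--Wright \cite{LW} raised it to $3/16-\eps$. Hide and Magee \cite{HM} constructed surfaces with $\lambda_1\to1/4$ from random covers. Anantharaman and Monk \cite{AM1,AM2} then proved that $\Pg(\lambda_1\leq 1/4-\eps)\to0$, the counterpart of Friedman's theorem on regular graphs \cite{Fri}. Their Moebius inversion formula \cite{AMM} is the tool that removes tangled surfaces from the trace formula in that proof. Hide, Macera and Thomas \cite{HMT} allowed $\eps$ to be a negative power of $g$, using the polynomial method of \cite{CGTV}. The recent preprint \cite{Ram} shows that $\lambda_1>1/4$ for more than $83\%$ of surfaces of large genus.

These results describe the typical position of $\lambda_1$. We keep $\eps$ fixed and study the exceptional set. We know of no earlier estimate that is exponentially small in $g$ and holds up to the threshold $1/4$.

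\subsection{Tangles of arbitrary size}

A \emph{multigeodesic} $\beta\subset X$ is a union of disjoint simple closed geodesics. A \emph{subsurface} $Y$ is the closure of a union of components of some $X\setminus\beta$; it need not be connected. We write $\chi(Y)=\mathrm{area}(Y)/2\pi$ for its absolute Euler characteristic.

\begin{defa}
A \emph{$B$-tangle} is a subsurface $Y\neq\emptyset,X$ with $\ell(\partial Y)\leq B\chi(Y)$.
\end{defa}

The two-dimensional tangles of \cite{MT,AMM} correspond to $\chi(Y)=1$. Let $\hat Y$ be the complete surface obtained by attaching a funnel to each boundary component of $Y$. We list its eigenvalues below $1/4$ as $\hat\lambda_1(Y)\leq\hat\lambda_2(Y)\leq\dots$, and continue the list with the constant value $1/4$. In particular $\hat\lambda_k(\emptyset)=1/4$ for all $k$.

\subsection{Exponential estimate on the exceptional set}

Here is the main result.

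\begin{thm}\label{t:main}
For every $\eps>0$ there is $B>0$ with the following property. For every $\delta>0$ there is $c>0$ such that, for large $g$ and with probability at least $1-e^{-cg}$, the surface $X$ contains a subsurface $Y$, either empty or a $B$-tangle with $\chi(Y)\leq\delta g$, for which
\[
\big|\min(\lambda_k(X),1/4)-\hat\lambda_k(Y)\big|\leq\eps\qquad\text{for all }k\geq1.
\]
\end{thm}

The probability of a tangle is easy to estimate, and we obtain the following tail bounds.

\begin{thm}\label{t:tail}
For every $\lambda\in(0,1/4)$ there are $B,C>0$ such that, for all $g\geq2$ and $k\geq1$,
\begin{align}
\Pg(\lambda_k\leq\lambda)&\leq(Ck/g)^k,\label{e:tail1}\\
\Pg(\lambda_1\leq\lambda\text{ and $X$ has no $B$-tangle with }\chi<k)&\leq(Ck/g)^k.\label{e:tail2}
\end{align}
\end{thm}

The case $k=1$ is the theorem of Anantharaman and Monk, with error $O(1/g)$. We do not use their theorem. The lower bound of Appendix~\ref{s:lower} shows that $\log\Pg(\lambda_k\leq\lambda)\sim-k\log g$ when $k\to\infty$ and $k=g^{o(1)}$. We do not determine the exact exponent when $k$ is a power of $g$.

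\subsection{Conditioning on rare events}

An exponential bound survives drastic changes of the model. If $\mathbb Q$ has relative entropy $H$ with respect to $\Pg$, then $\mathbb Q(E)\leq(H+\log2)/\log(1/\Pg(E))$ for every event $E$. This gives the following.

\begin{cor}
Let $\mathbb Q_g$ be probability measures on $\cM_g$ of relative entropy $o(g)$ with respect to $\Pg$. Then the conclusion of Theorem~\ref{t:main} holds with $\mathbb Q_g$-probability tending to $1$.
\end{cor}

For example, one may condition $\Pg$ on an arbitrary event of probability $e^{-o(g)}$. No integration formula is needed for the conditioned measure.

\subsection{Switchings on graphs and twists on hyperbolic surfaces}

The probabilistic core of the article is a Poincar\'e inequality for bounded functions. Small tangles cannot affect it, so none has to be discarded.

\begin{thm}\label{t:bounded}
For all $\lambda\in(0,1/4)$ and $\delta>0$ there is $c>0$ such that, for large $g$ and with probability at least $1-e^{-cg}$, every $f\in H^1(X)$ with values in $[-1,1]$ and mean value $\bar f$ satisfies
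\[
\int_X|\nabla f|^2\geq\lambda\int_X(f-\bar f)^2-\delta g.
\]
\end{thm}

For small $\delta$, the order $g$ of the exponent is optimal (Appendix~\ref{s:lower}).

Let us explain the proof. Suppose that the inequality fails, and let $f$ be the function for which it fails most. Twist $X$ by a fixed distance along a typical multigeodesic $\beta$ of length $L\asymp g$, to get a surface $X'$. Up to an error $O(\sqrt L)$ in $L^2$, the function $f$ belongs to a list of $e^{o(g)}$ functions which depends only on $X'$.

Now average $f$ at distance $r$ on the left and on the right of a geodesic. If $\lambda=s(1-s)$, the two averages have covariance at least of order $e^{-2(1-s)r}$, while the error contributes a variance of order $e^{-r}$. The covariance dominates precisely because $s>1/2$. The twist lowers it along $\beta$, so $\beta$ is an exponentially atypical multigeodesic of $X'$. Since twisting preserves the Weil--Petersson measure, such surfaces $X$ are exponentially rare.

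Several ingredients have earlier models. The twist plays the role of a switching in a random regular graph \cite{Wor}, and the comparison of signal and error is the one behind the Kesten--Stigum threshold \cite{KS}. Treating the bounded and the peaked parts of a function separately goes back to Kahn and Szemer\'edi \cite{FKS}. Backhausz and Szegedy \cite{BS} used counting to constrain eigenvectors of random regular graphs. The martingale in \S\ref{s:atyp} is in the spirit of Chaika--Eskin \cite{CE}, and \S\ref{s:tangles} adapts Mirzakhani's treatment of the Cheeger constant \cite{Mir13}.

\section{Tangles and thin parts in random surfaces}\label{s:tangles}

This section collects rough estimates, none of which sees the optimal gap.

\subsection{Notation and standard facts}

\begin{nota}
We write $|E|$ for the area of $E$, and $X_{<R}$ for the set of points of injectivity radius less than $R$. Functions are real valued. We let $\|f\|$ be the $L^2$ norm, $\cD(f)=\int|\nabla f|^2$, and $f^\circ=f-\bar f$. The spectral measure of $f^\circ$, divided by $|X|$, is denoted by $\nu_f$; its mass is at most $1$ if $|f|\leq1$. An event is \emph{exponentially likely} if its complement has probability at most $e^{-cg}$ for some $c>0$ and all large $g$.
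\end{nota}

For $x=s(1-s)$, the average over a circle of radius $d$ of an eigenfunction with eigenvalue $x$ is its value at the centre multiplied by
\[
P_x(d)=\frac1\pi\int_0^\pi(\cosh d+\sinh d\cos\vartheta)^{s-1}\,d\vartheta.
\]
When $x\leq1/4$ we take $s=s(x)\in[1/2,1]$, and then $|P_y|\leq P_x\leq1$ for $y\geq x$. The integral shows that, uniformly for $x$ in compact subsets of $[0,1/4)$,
\begin{equation}\label{e:sph}
e^{(1-s)d}P_x(d)\ \text{ increases from $1$ to a finite limit as $d$ goes from $0$ to $\infty$.}
\end{equation}

Given a non-empty closed set $Z$ and $R>0$, let $\omega_1$ and $\omega_2$ be the cosine and sine of $\frac\pi2\min(1,\mathrm{dist}(\cdot,Z)/R)$. The IMS localization formula gives
\begin{equation}\label{e:ims}
\cD(\omega_1f)+\cD(\omega_2f)\leq\cD(f)+\frac{\pi^2}{4R^2}\|f\|^2.
\end{equation}
Recall also that $\cD(f)\geq\frac14\|f\|^2$ on a complete hyperbolic cylinder, hence for functions supported in collars or funnels.

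\subsection{Weil--Petersson volumes}

Let $W_k=(4\pi^2)^k\,k!\,k^{-3/2}$. We use three published results.
\begin{itemize}
\item One has $V_{h,n}(x_1,\dots,x_n)\leq e^{\sum x_i/2}V_{h,n}$ and $V_{h-1,n+4}\leq V_{h,n+2}$ \cite[Lemma 3.2]{Mir13}.
\item For fixed $n$, one has $V_{h,n}\asymp W_{2h-2+n}$ \cite{MZ}. With the previous item, this gives $V_{h,n}\leq CW_{2h-2+n}$ for all $(h,n)$.
\item Sum a function $F\geq0$ of the lengths over the ordered multigeodesics of a given topological type with $n$ components. The expectation is $V_g^{-1}\int F(x)V(x)\prod x_i\,dx_i$, where $V(x)$ is the product of the volumes of the complementary pieces \cite{Mir07}. This holds up to symmetry factors, which increase it by at most $2^n$.
\end{itemize}

Consider the topological types of possibly disconnected surfaces with $\chi=k$ and $n$ labelled boundary circles, all of whose components are hyperbolic and have boundary. Let $\cV_{k,n}$ be the sum over these types of the product of the volumes $V_{h_i,n_i}$ of the components.

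\begin{lem}\label{l:vol}
We have $\cV_{k,n}\leq C^nn^{n/3}W_k$.
\end{lem}

\begin{proof}
Let there be $q$ components, with $n_i$ boundary circles and $\chi=k_i$. Then
\[
\cV_{k,n}\leq(4\pi^2)^k\sum_q\frac{C^q}{q!}\sum_{(n_i)}\frac{n!}{\prod n_i!}\sum_{(k_i)}\prod_i k_i!\,k_i^{-3/2}.
\]
Put $m_i=\max(n_i-2,1)\leq\min(k_i,n_i)$ and $m=\sum m_i$. Multinomial coefficients increase with their entries, so $\prod k_i!/k!\leq\prod m_i!/m!\leq\prod n_i!/m!$. Since $2n/3\leq q+m\leq2n$, we have $n!/(q!\,m!)\leq4^nn^{n/3}$. The largest $k_i$ is at least $k/q$, so $\sum_{(k_i)}\prod k_i^{-3/2}\leq C^qk^{-3/2}$. Finally there are $2^{n-1}$ compositions $(n_i)$ of $n$.
\end{proof}

\begin{prp}\label{p:sub}
There is an absolute constant $C_0$ such that, for $1\leq k\leq2g-3$, the probability that $X$ has a subsurface with $\chi(Y)=k$ and $\ell(\partial Y)\leq L$ is at most $C_0e^{C_0L}\binom{2g-2}{k}^{-1}$. Consequently, for every $B$ there are $\alpha\in(0,1)$ and $C$ such that, for all $k\geq1$,
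\begin{equation}\label{e:tangleprob}
\Pg(\text{$X$ has a $B$-tangle with }k\leq\chi\leq\alpha g)\leq\min\big((Ck/g)^k,\,C2^{-k}\big).
\end{equation}
\end{prp}

\begin{proof}
Let $k'=2g-2-k$. The expected number of such subsurfaces is at most
\[
\frac{e^L}{V_g}\sum_{n\geq1}\frac{2^{n+1}}{n!}\,\cV_{k,n}\cV_{k',n}\frac{L^{2n}}{(2n)!}
\leq Ce^L\,\frac{W_kW_{k'}}{W_{2g-2}}\sum_{n\geq1}\frac{(CL)^{2n}}{(2n)!},
\]
which gives the first claim. For $j\leq g$, a $B$-tangle with $\chi=j$ therefore has probability at most $C_0(e^{C_0B}j/g)^j$. With $\alpha=e^{-C_0B}/20$, these bounds are at least halved at each step while $j\leq\alpha g$. Summing them gives \eqref{e:tangleprob}.
\end{proof}

\subsection{Thin parts and the number of small eigenvalues}

Let $N_\lambda(X)$ be the number of eigenvalues in $[0,\lambda]$.

\begin{prp}\label{p:thin}
Let $R,\eta,A>0$ and $\lambda<1/4$. For large $g$, each of the events $|X_{<R}|\geq\eta g$ and $N_\lambda(X)\geq\eta g$ has probability at most $e^{-Ag}$.
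\end{prp}

\begin{proof}
A shortest non-trivial loop at a point of $X_{<R}$ is simple, and is homotopic to a simple closed geodesic of length less than $2R$. Working in the annular cover, one sees that the points giving a fixed geodesic have area at most $4\sinh R$. If $|X_{<R}|\geq\eta g$, we can thus choose $j=\lceil\eta g/C_R\rceil$ points, more than $2R$ apart, which give distinct geodesics. The loops are disjoint, so the geodesics are disjoint. By Lemma~\ref{l:vol}, the expected number of such multigeodesics is at most $C_R^j\,\cV_{2g-2,2j}/(j!\,V_g)\leq(C'_Rj^{-1/3})^j$. This proves the first claim.

The second follows from the first and from the deterministic bound
\begin{equation}\label{e:N}
N_\lambda(X)\leq C_\lambda\big(|X_{<R}|+ge^{-(2s-1)R}\big),\qquad R\geq1,\quad s=s(\lambda).
\end{equation}
To prove it, let $K=\sum u_j^2$, the sum being over an orthonormal basis of eigenfunctions with eigenvalue at most $\lambda$. If the injectivity radius at $z$ is at least $\rho$, Bessel's inequality for the indicator of the ball $B(z,\rho)$ and \eqref{e:sph} give
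\[
K(z)\leq|B(z,\rho)|\Big(2\pi\int_0^\rho e^{-(1-s)t}\sinh t\,dt\Big)^{-2}.
\]
This is $O(e^{-(2s-1)\rho})$ for $\rho\geq1$. Apply \eqref{e:ims} with $Z=X\setminus X_{<\operatorname{argsh}1}$ and with a large width, depending on $\lambda$, in place of $R$. The function $\omega_2u_j$ is supported in collars \cite[Theorem 4.1.6]{Bus}, so $\|\omega_1u_j\|^2\geq c_\lambda$. Hence $N_\lambda(X)\leq c_\lambda^{-1}\int\omega_1^2K$. On the support of $\omega_1$ the injectivity radius is bounded below in terms of $\lambda$, and \eqref{e:N} follows.
\end{proof}

\subsection{Straightening domains}

\begin{lem}\label{l:straight}
Let $U\subset X$ be a compact domain with smooth boundary. There is a subsurface $U^*$ with $\ell(\partial U^*)\leq\ell(\partial U)$ and $|U\triangle U^*|\leq\ell(\partial U)$. If $U$ is disjoint from a subsurface $Y$, then $Y\cup U^*$ is a subsurface.
\end{lem}

\begin{proof}
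A contractible component $\gamma$ of $\partial U$ bounds a disc of area at most $\ell(\gamma)$. Any other component can be moved onto its geodesic representative $\gamma^*$ along perpendiculars in the annular cover. In Fermi coordinates, the area swept is at most $\int_\gamma|\sinh y|\,|dt|\leq\ell(\gamma)$. Subtract the multiplicities of these $2$-chains from $\mathbf 1_U$. We get an integer valued function $w$, locally constant off the multigeodesic $\bigcup\gamma^*$, with $\int|\mathbf 1_U-w|\leq\ell(\partial U)$. Take for $U^*$ the closure of $\{w\geq1\}$. If $U\cap Y=\emptyset$, no $\gamma^*$ crosses $\partial Y$.
\end{proof}

\begin{prp}\label{p:cheeger}
There is $\lambda_*>0$ such that, for every $\delta>0$, it is exponentially likely that $\nu_f([0,\lambda_*])\leq\delta$ for all $f$ with $|f|\leq1$.
\end{prp}

\begin{proof}
Fix $\eta>0$ and let $b=\log2/(2C_0)$. As $\binom{2g-2}k\geq2^k$ for $k\leq g-1$, it is exponentially likely that there is no $b$-tangle with $\eta g\leq\chi\leq g-1$. Lemma~\ref{l:straight} then gives $|U|\leq C\ell(\partial U)+2\pi\eta g$ whenever $|U|\leq|X|/2$, with $C$ absolute.

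Let $f$ be smooth, with $|f|\leq1$ and median $m$. The coarea formula for $(f-m)_\pm^2$ gives
\[
\|f-m\|^2\leq2C\|f-m\|\,\cD(f)^{1/2}+16\pi\eta g.
\]
Hence $\int(2\lambda_*-x)\,d\nu_f(x)\leq C'\eta$, with $\lambda_*=1/(8C^2)$. For an arbitrary $f$ with $|f|\leq1$, apply this to its image under the heat semigroup at a time $t\geq1/\lambda_*$. We obtain
\[
\nu_f([0,\lambda_*])\leq C''\eta\, e^{2t\lambda_*}+2e^{-2t\lambda_*}.
\]
It remains to choose $t$ large and then $\eta$ small.
\end{proof}

\section{Counting multigeodesics on a fixed surface}

We now prove two deterministic statements. Atypical multigeodesics have growth exponent less than $1$, whereas equidistributed ones have exponent close to $1$, even at lengths proportional to $g$.

\begin{nota}
We write $T^1X=\Gamma\backslash G$ with $G=\mathrm{PSL}_2(\R)$. The geodesic flow is $\phi^t$, and $-v$ is the vector opposite to $v$. For $F:T^1X\to\R$, we let $\bar F$ be its Liouville mean and $\|F\|_{\Lip}$ the sum of its supremum norm and its Lipschitz constant. The integral $\int_\beta F$ is over the unit vectors tangent to $\beta$, in \emph{both} directions.

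We let $\cB_T(X)$ be the set of multigeodesics each of whose components has length at least $T$ and meets $X\setminus X_{<1}$. A point $p\in\beta$ is \emph{$R$-free} if $B(p,R)$ is an embedded hyperbolic disc which meets $\beta$ only in a diameter.
\end{nota}

\subsection{Atypical multigeodesics}\label{s:atyp}

The next bound requires no spectral gap.

\begin{prp}\label{p:upper}
Let $h\in G$, $M\geq1$ and $\kappa\in(0,1)$. There are $C>0$ and $c\in(0,1)$ with the following property. Let $X\in\cM_g$, $T\geq1$, $\|a\|_{\Lip}\leq M$ and $b(v)=a(vh)-a(v)$. Then
\[
\sum_{\beta\in\cB_T(X)}e^{-2\ell(\beta)}\leq e^{Cg}
\qquad\text{and}\qquad
\sum_{\substack{\beta\in\cB_T(X)\\ \int_\beta b\,\geq\,\kappa\ell(\beta)}}e^{-(1-2c)\ell(\beta)}\leq\exp(Cge^{-cT}).
\]
\end{prp}

\begin{proof}
We claim that there is $C_1=C_1(h,M)\geq1$ such that, for $t\geq1$ and $0\leq\sigma\leq1$,
\begin{equation}\label{e:pressure}
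\sum_{t\leq\ell(\gamma)<t+1}e^{\sigma\int_\gamma b}\leq C_1g\,e^{(1+C_1\sigma^2)t},
\end{equation}
where $\gamma$ runs over the primitive closed geodesics meeting $X\setminus X_{<1}$.

This implies the proposition. Indeed, the sum of a multiplicative weight over multigeodesics is at most the exponential of its sum over single geodesics. For the first bound take $\sigma=0$. For the second take $\sigma=\kappa/(4C_1)$ and $c=C_1\sigma^2$, so that $e^{-(1-2c)\ell(\beta)}\leq e^{\sigma\int_\beta b-(1+2c)\ell(\beta)}$ for each $\beta$ in the sum.

Write $h$ as a product of four upper or lower triangular unipotent matrices. Then $b$ telescopes into four functions of the same form. Reversing vectors exchanges the two unipotent subgroups. By convexity of the exponential, it is thus enough to prove \eqref{e:pressure} for oriented geodesics, $0\leq\sigma\leq8$ and $h=n_{x_0}$. Here $(n_x)$ is the unstable subgroup, so that $\phi^u(vn_x)=(\phi^uv)n_{e^ux}$.

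Fix $v$. For $x\in[-1,1]$ put $b_u(x)=b(\phi^u(vn_x))$ and $I(x)=\int_0^tb_u(x)\,du$. The function $b_u$ is $Ce^u$-Lipschitz. It is also the difference between a bounded function and its translate by $x_0e^{-u}$. If $\IE_j$ denotes averaging over dyadic intervals of length $2^{-j}$, we get
\[
|b_u-\IE_jb_u|\leq C2^{-j}e^u,\qquad|\IE_jb_u|\leq C2^je^{-u}.
\]
Integrating in $u$, we see that $\IE_0I$, all the increments $\IE_{j+1}I-\IE_jI$, and $I-\IE_{\lceil2t\rceil}I$ are bounded by a constant. The Azuma--Hoeffding inequality yields
\begin{equation}\label{e:azuma}
\int_{-1}^1e^{\sigma I(x)}\,dx\leq Ce^{C\sigma^2t}.
\end{equation}

Cover the unit vectors based in $X\setminus X_{<1}$ by $O(g)$ balls of small fixed radius. Suppose that $\gamma$ passes through the ball centred at $v$. By the local product structure, $\gamma$ is forward asymptotic to $vn_{x_\gamma}$ for some $|x_\gamma|\leq1/2$. If $|x-x_\gamma|\leq e^{-t}/2$, then $\phi^u(vn_x)$ follows $\gamma$ within $C(e^{-u}+e^{u-t})$ for $0\leq u\leq t$. Hence $\int_\gamma b=I(x)+O(1)$.

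Each $x$ lies in boundedly many of these intervals. Indeed, in $\IH$, the deck transformation of $\gamma$ sends the base point of $v$ into a ball of bounded radius determined by $x$, and the orbit of that point is $1$-separated. Summing \eqref{e:azuma} over the centres $v$ proves \eqref{e:pressure}.
\end{proof}

\subsection{Equidistributed multigeodesics}

\begin{prp}\label{p:supply}
Let $M,R\geq2$ and $\eta\in(0,1/2)$. For every large $T$ there is $c_T>0$ such that the following holds for large $g$. Suppose that $|X_{<10T}|\leq g/T$ and $\|F\|_{\Lip}\leq M$. Then $\sum e^{-(1-\eta)\ell(\beta)}\geq c_T$, where the sum is over the multigeodesics $\beta$ such that:
\begin{enumerate}
\item[(a)] $\ell(\beta)\geq g/T^3$, and each component has length at least $T$ and contains an $R$-free point;
\item[(b)] the points which are not $R$-free have total length at most $\eta\,\ell(\beta)$;
\item[(c)] $\int_\beta F\geq2(\bar F-\eta)\ell(\beta)$.
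\end{enumerate}
\end{prp}

Short normal segments through free points are disjoint, so (b) implies $\ell(\beta)\leq Cg$ with $C$ absolute.

\begin{proof}
We construct $\beta$ at random. Let $K$ be a large absolute multiple of $M/\eta$. We use the standard stability of broken geodesics in $\IH$. There is $D=D(K)$ such that, for large $T$, a bi-infinite broken geodesic with sides at least $T$ and angles at least $K^{-2}$ lies within Hausdorff distance $D$ of a line, onto which its vertices project in order. Put $R'=R+2D$.

\emph{Step 1: an embedded graph.} Choose $n=\lfloor g/T^3\rfloor$ independent uniform points of $X$. Consider the geodesic arcs with length in $[T,T+1]$ joining two different points. Select each one independently with probability $p$, chosen so that $Kn$ arcs are selected on average. Then $p\leq CKT^3e^{-T}$. The intensity of the selected arcs is a multiple of Liouville measure in the initial vector. Discard a selected arc if
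\begin{itemize}
\item one of its ends is in $X_{<10T}$; or
\item it makes an angle less than $K^{-2}$ with another selected arc at a common end; or
\item it passes within $R'$ of a selected arc with which it has no common end.
\end{itemize}
The expected proportions of arcs discarded by the successive rules are
\[
O(1/T),\qquad O(1/K),\qquad O(Kn\,e^{R'}T^2/g)=O(Ke^{R'}/T).
\]
For the second, note that an arc surviving the first rule is the only one between its ends. For the third, note that arcs with no common end are independent, and that the $R'$-neighbourhood of an arc has area $O(e^{R'}T)$. For large $T$, we therefore discard $O(n)$ arcs on average.

The remaining arcs form an embedded graph. In its preimage in $\IH$, two distinct edges either meet at a common end with angle at least $K^{-2}$, or are at least $R'$ apart. In particular the lifted vertices are $1$-separated.

\emph{Step 2: the multigeodesic.} Delete suitable edges of a spanning forest, at most $n$ in all, to make every degree even. At each vertex, join the edges in consecutive pairs in the cyclic order. We obtain closed broken geodesics, which become simple and disjoint after a small perturbation. Let $\beta$ be the union of their geodesic representatives.

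Each remaining edge $e$ projects to a segment $\beta_e$ whose ends are within $D$ of those of $e$. By the separation in Step 1, the points of $\beta_e$ further than some $D'(K,R)$ from its ends are $R$-free. The same separation shows that the representatives are distinct. They lie outside $X_{<8T}$, so each is longer than $T$. Thus (b) and the second part of (a) hold for large $T$. Since $e$ and $\beta_e$ approach each other exponentially away from their ends,
\[
\Big|\int_eH-\int_{\beta_e}H\Big|\leq C_{K,M},\qquad\text{where }H=F-\bar F+\eta.
\]

We have $\bar H=\eta$ and $|H|\leq3M$. For our choice of $K$ and large $T$, it follows that
\[
\IE\int_\beta H\geq2\eta TKn-CMTn-C_{K,M}Kn\geq\eta TKn.
\]
Also $\int_\beta H\leq6M\ell(\beta)\leq CMg$. Hence $\int_\beta H\geq\eta TKn/2$ with probability at least some $c_T>0$ independent of $g$. On this event (c) holds, and $\ell(\beta)\geq Tn$, which completes (a).

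\emph{Step 3: no outcome is too likely.} Fix a multigeodesic $\beta_0$ of length $L\geq Tn$, and condition on the $n$ points. Suppose that $\beta=\beta_0$. Then there is a subset $V$ of the points, with $1$-separated preimage in $\IH$, such that at least $j=\lceil L/(T+1)\rceil$ selected arcs have both ends in $V$ and a lift within $D$ of a lift of $\beta_0$. For each $V$ there are at most $C_KLT$ arcs of this kind. For large $T$, the probability that $\beta=\beta_0$ is therefore at most
\[
2^n\,\frac{(C_KLTp)^j}{j!}\leq2^{L/T}\big(C'_KT^5e^{-T}\big)^{L/(T+1)}\leq e^{-(1-\eta)L}.
\]
Summing over the outcomes in the event of Step 2 gives the result.
\end{proof}

\section{The twisting argument}

In this section we prove Theorem~\ref{t:bounded}. Fix $\lambda$, $\delta\in(0,1)$ and $\lambda'\in(\lambda,1/4)$, and put $s=s(\lambda)$, $s'=s(\lambda')$. After decreasing $\lambda_*$, we may assume that $\lambda_*<\lambda$. Define
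\[
Q_X(f)=\cD(f)-\lambda\|f^\circ\|^2,\qquad\cE(X)=\min\{Q_X(f):f\in H^1(X),\ |f|\leq1\}.
\]
The minimum is attained, by Rellich's theorem. We have to show that $\cE(X)\geq-\delta g$ is exponentially likely.

\subsection{Recovering a minimizer after a twist}

Given a multigeodesic $\beta\subset X$, let $X^\beta$ be the surface obtained by a left twist of distance $10$ along every component. We identify $X\setminus\beta$ with $X^\beta\setminus\beta$, and hence $L^2(X)$ with $L^2(X^\beta)$.

\begin{lem}\label{l:net}
For every $X'\in\cM_g$ and integer $L\geq1$ there is a set $\cN_L(X')$ of functions $X'\to[-2,2]$ with
\[
\#\cN_L(X')\leq\big(1+2\sqrt{|X'|/L}\,\big)^{N_{\lambda'}(X')}
\]
and the following property. If $X'=X^\beta$ with $\ell(\beta)\leq L$, and if $f$ is a minimizer on $X$, then $\|\psi-f^\circ\|^2\leq C_2L$ for some $\psi\in\cN_L(X')$. Here $C_2$ depends only on $\lambda,\lambda'$.
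\end{lem}

\begin{proof}
Let $d=\mathrm{dist}(\cdot,\beta)$ and $f_1=\max(-d,\min(f,d))$. This function vanishes on $\beta$, so it belongs to $H^1(X')$. It equals $f$ outside a set of area at most $3L$. Thus $\cD(f_1)\leq\cD(f)+3L$ and $\|f-f_1\|^2\leq\int|f-f_1|\leq3L$, which gives $Q_{X'}(f_1)\leq\cE(X)+6L$. By symmetry $\cE(X)\leq\cE(X')+6L$. So $f_1$ belongs to the set
\[
\mathcal K=\{u\in H^1(X'):|u|\leq1,\ Q_{X'}(u)\leq\cE(X')+12L\},
\]
which depends only on $X'$ and $L$. For $u,u'\in\mathcal K$ we have $|(u+u')/2|\leq1$, so
\[
Q_{X'}(u-u')=2Q_{X'}(u)+2Q_{X'}(u')-4Q_{X'}\big(\tfrac{u+u'}2\big)\leq48L.
\]
Let $\Pi$ be the spectral projector of $X'$ on $(0,\lambda']$. For every $w$,
\[
Q_{X'}(w)\geq(\lambda'-\lambda)\|w^\circ\|^2-\lambda'\|\Pi w\|^2.
\]
Hence $\|\Pi(u-u')\|^2\leq L$ implies $\|(u-u')^\circ\|^2\leq49L/(\lambda'-\lambda)$. Choose a maximal family of elements $u\in\mathcal K$ whose projections are $\sqrt L$-separated, and let $\cN_L(X')$ consist of the functions $u^\circ$. The projections have norm at most $|X'|^{1/2}$, so a comparison of volumes bounds the cardinality.
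\end{proof}

\subsection{Correlation between the two sides of a geodesic}

Fix a smooth even probability density $\zeta$ supported in $[-1,1]$, and a large number $r$. For $v\in T^1X$, let $z_v(t,y)$ be the point at signed distance $y$ to the left of $\phi^tv$. The \emph{left average} of a bounded function $u$ is
\[
Au(v)=\iint\zeta(t)\,\zeta(y-r)\,u(z_v(t,y))\,dt\,dy.
\]
It only involves the ball of radius $r+2$ around the base point of $v$. The area element is $\cosh y\,dt\,dy$. So, if this ball $U$ is embedded,
\begin{equation}\label{e:noise}
|Au(v)|^2\leq Ce^{-r}\int_Uu^2.
\end{equation}
Let $h\in G$ be such that $vh$ is the parallel transport of $v$ to $z_v(0,r+3)$ along the perpendicular. For a small constant $\theta\in(0,1]$, put
\begin{align*}
a_u(v)&=Au(v)\,Au(-v),\qquad b_u(v)=a_u(vh)-a_u(v),\\
F_u(v)&=a_u(vh)-Au(v)\,Au(-\phi^{10}v)-\theta\sum_{w}|Au(w)|^2,
\end{align*}
where $w$ runs over $vh$, $-(vh)$, $v$ and $-\phi^{10}v$. The kernel of $A$ is smooth and compactly supported. So there is $M=M(r)$ with $\|a_u\|_{\Lip},\|F_u\|_{\Lip}\leq M$ whenever $|u|\leq2$. In that case we also have $|b_u|\leq8$ and $|F_u|\leq24$.

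\begin{lem}\label{l:signal}
There are $\theta,c_1\in(0,1)$, depending only on $\lambda_*,\lambda,\lambda'$, such that the following holds for large $r$. If $|f|\leq1$, $Q_X(f)\leq-\delta g$ and $\nu_f([0,\lambda_*])\leq e^{-2r}$, then the Liouville mean of $F_{f^\circ}$ is at least
\[
\kappa:=c_1\delta\, e^{-2(1-s)r}.
\]
\end{lem}

\begin{proof}
Take two points with fixed Fermi coordinates, at distance $d$ in $\IH$. The Liouville mean of the product of the values of $f^\circ$ at these points is $\int P_x(d)\,d\nu_f(x)$. The mean of $F_{f^\circ}$ is therefore $\int\Psi\,d\nu_f$, where
\[
\Psi(x)=\IE\big[P_x(d_0)-P_x(d_{10})-4\theta P_x(d_+)\big].
\]
Here $(t,y)$ and $(t',y')$ are independent with density $\zeta(t)\zeta(y-r)$. The number $d_\tau$ is the distance from $(t,y)$ to $(t'+\tau,-y')$, and $d_+$ is the distance from $(t,y)$ to $(t',y')$. The formula $\cosh d_+=\cosh y\cosh y'\cosh(t-t')-\sinh y\sinh y'$ and its analogue for $d_\tau$ give, as $r\to\infty$,
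\[
e^{d_\tau}\sim e^{y+y'}\cosh^2\Big(\frac{t-t'-\tau}2\Big),\qquad e^{d_+}\geq\tfrac18e^{2r-2}(t-t')^2.
\]

Let $x\in[\lambda_*,\lambda']$ and $\sigma=2(1-s(x))$, so that $\sigma$ stays in a compact subset of $(0,1)$. Since $|t-t'|\leq2$, \eqref{e:sph} gives
\[
\IE[P_x(d_0)-P_x(d_{10})]\geq ce^{-\sigma r}\big((\cosh1)^{-\sigma}-(\cosh4)^{-\sigma}-o(1)\big).
\]
It also gives $\IE P_x(d_+)\leq Ce^{-\sigma r}\,\IE|t-t'|^{-\sigma}\leq C'e^{-\sigma r}$. For small $\theta$ and large $r$, we conclude that $\Psi(x)\geq c'e^{-\sigma r}$ on $[\lambda_*,\lambda']$.

For $x\geq\lambda'$, the bound $|P_x|\leq P_{\lambda'}$ gives $|\Psi(x)|\leq Ce^{-2(1-s')r}$. Everywhere $|\Psi|\leq6$. Finally, $Q_X(f)=|X|\int(x-\lambda)\,d\nu_f\leq-\delta g$ forces $\nu_f([0,\lambda])\geq\delta/4$. Thus
\[
\int\Psi\,d\nu_f\geq c'(\delta/4-e^{-2r})e^{-2(1-s)r}-Ce^{-2(1-s')r}-6e^{-2r}.
\]
The first term dominates because $s>s'$.
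\end{proof}

The next lemma says that the twist can be detected from an approximation of $f$.

\begin{lem}\label{l:detect}
Let $r$ be large in terms of $\lambda_*,\lambda,\lambda',\delta$. Let $R=4r+20$ and $\eta\leq\kappa/256$. Let $\beta\subset X$ satisfy condition \textup{(b)} of Proposition~\ref{p:supply}, and let $u$ and $\psi$ be functions on $X$ and $X^\beta$ bounded by $2$. If
\[
\int_\beta F_u\geq\tfrac32\kappa\,\ell(\beta)\ \text{ in }X\qquad\text{and}\qquad\|\psi-u\|^2\leq2C_2\,\ell(\beta),
\]
then $\int_\beta b_\psi\geq\kappa\,\ell(\beta)$ in $X^\beta$.
\end{lem}

\begin{proof}
To a vector $v$ tangent to $\beta$ in $X$, associate the vector $v'$ tangent to $\beta$ in $X^\beta$ which has the same left side. We fix the sign of the twist so that the right side of $v'$ is that of $\phi^{10}v$.

Suppose that $v$ is based at an $R$-free point. Then $v'$ is based at a $2\rho$-free point, where $\rho=2r+5$. The averages defining $a_u(vh)$ only involve the left half of the ball of radius $\rho$. Viewing $u$ as a function on $X^\beta$, we therefore have
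\[
b_u(v')=a_u(vh)-Au(v)\,Au(-\phi^{10}v).
\]
We apply twice the inequality $|(x+d)(y+e)-xy|\leq\theta(x^2+y^2)+\theta^{-1}(d^2+e^2)$. With \eqref{e:noise}, it gives
\[
b_\psi(v')\geq F_u(v)-C\theta^{-1}e^{-r}\int_{B(v',\rho)}(\psi-u)^2.
\]
The $2\rho$-free points within distance $\rho$ of a given point of $X^\beta$ lie on one segment of length $4\rho$. We integrate over the free vectors, and use $|b_\psi|+|F_u|\leq32$ for the others. This gives
\[
\int_\beta b_\psi\geq\big(\tfrac32\kappa-64\eta-CC_2\theta^{-1}re^{-r}\big)\ell(\beta).
\]
Since $2(1-s)<1$, we have $re^{-r}=o(\kappa)$ as $r\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{t:bounded}}

Fix $r$ as in Lemmas~\ref{l:signal} and~\ref{l:detect}. This fixes $h,M,\kappa,R$, and then the constant $c$ of Proposition~\ref{p:upper}. Let $\eta=\min(c,\kappa/256)$, and let $T$ be large.

Let $\cS$ be the set of pairs $(X,\beta)$ such that $\beta$ satisfies (a) and (b), and such that $\int_\beta F_{f^\circ}\geq\frac32\kappa\,\ell(\beta)$ for some minimizer $f$ on $X$. The last condition is closed, by compactness of minimizers, so $\cS$ is measurable. Let $\cS'$ be its image under $(X,\beta)\mapsto(X^\beta,\beta)$.

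For each isotopy class of $\beta$, this map is a translation in Fenchel--Nielsen coordinates, and it commutes with the stabilizer of $\beta$ in the mapping class group. The Weil--Petersson volume is $\prod d\ell_i\,d\tau_i$ in these coordinates \cite{Wol}. Hence
\begin{equation}\label{e:switch}
\IE\sum_{\beta:\,(X,\beta)\in\cS}e^{-(1-c)\ell(\beta)}=\IE\sum_{\beta:\,(X',\beta)\in\cS'}e^{-(1-c)\ell(\beta)},
\end{equation}
where $X$ and $X'$ both have law $\Pg$.

\emph{The left side.} Let $\Omega$ be the event that $|X_{<10T}|\leq g/T$ and that $\nu_f([0,\lambda_*])\leq e^{-2r}$ whenever $|f|\leq1$. It is exponentially likely, by Propositions~\ref{p:thin} and~\ref{p:cheeger}. Suppose that $X\in\Omega$ and $\cE(X)<-\delta g$, and let $f$ be a minimizer. By Lemma~\ref{l:signal}, the multigeodesics given by Proposition~\ref{p:supply} for $F=F_{f^\circ}$ satisfy $(X,\beta)\in\cS$. The left side of \eqref{e:switch} is thus at least
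\[
c_T\,\Pg(\Omega\cap\{\cE<-\delta g\}).
\]

\emph{The right side.} Let $(X',\beta)\in\cS'$. Each component of $\beta$ has an $(R-10)$-free point in $X'$, so $\beta\in\cB_T(X')$. Moreover $g/T^3\leq\ell(\beta)\leq Cg$. By Lemmas~\ref{l:net} and~\ref{l:detect}, there is $\psi\in\cN_{\lceil\ell(\beta)\rceil}(X')$ with $\int_\beta b_\psi\geq\kappa\,\ell(\beta)$. We sum Proposition~\ref{p:upper} over $\lceil\ell(\beta)\rceil$ and $\psi$, and find that
\[
\sum_{\beta:\,(X',\beta)\in\cS'}e^{-(1-c)\ell(\beta)}\leq Cg\,(CT^{3/2})^{N_{\lambda'}(X')}\exp\big(-cg/T^3+Cge^{-cT}\big).
\]
Take $T$ so large that $Ce^{-cT}\leq c/(4T^3)$. For some $\eta'>0$, the sum is then at most $e^{-cg/(2T^3)}$ whenever $g$ is large and $N_{\lambda'}(X')\leq\eta'g$.

For every $X'$ the sum is at most $e^{C'g}$, by the first bound of Proposition~\ref{p:upper} and $\ell(\beta)\leq Cg$. By Proposition~\ref{p:thin} with $A=C'+1$, the surfaces with $N_{\lambda'}(X')>\eta'g$ contribute at most $e^{-g}$.

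The right side of \eqref{e:switch} is therefore exponentially small, and so is $\Pg(\cE<-\delta g)$.\qed

\section{From bounded functions to eigenvalues}

\subsection{The maximal tangle}

Fix $\eps\in(0,1/20)$ and let $\lambda=1/4-\eps$. Choose $R$ with $\pi^2/(4R^2)\leq\eps$, and $B>4R$ with $\frac14\big(\frac B{B+2\pi}\big)^2\geq\lambda$. Let $\alpha$ be as in \eqref{e:tangleprob}. In proving Theorem~\ref{t:main} we may assume that $\delta\leq\alpha/2$ and $(2\pi+B\sinh R)\delta\leq\eps$.

It is exponentially likely that $X$ has no $B$-tangle with $\delta g\leq\chi\leq\alpha g$, and we assume this from now on. Among the subsurfaces with $\chi\leq\alpha g$, the empty one included, let $Y$ maximize
\[
B\chi(Y)-\ell(\partial Y).
\]
The maximum is non-negative. So $Y$ is empty, or it is a $B$-tangle with $\chi(Y)<\delta g$.

\begin{lem}\label{l:core}
For large $g$, the $R$-neighbourhood of $Y$ in $\hat Y$ embeds in $X$. Every compact smooth domain $U\subset X\setminus Y$ with $|U|\leq\alpha g$ satisfies $\ell(\partial U)\geq\frac B{B+2\pi}|U|$.
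\end{lem}

\begin{proof}
If the neighbourhood does not embed, there is a simple geodesic arc of length at most $2R$ outside $Y$, orthogonal to $\partial Y$ at both ends. With the boundary curves that it meets, it determines a pair of pants. Adding this pair of pants to $Y$ increases $\chi$ by $1$ and the boundary length by at most $4R<B$. This contradicts maximality.

For the second claim we may assume that $\ell(\partial U)\leq|U|$. By Lemma~\ref{l:straight}, $Y\cup U^*$ is a subsurface with $\chi\leq\delta g+\alpha g/\pi\leq\alpha g$. Its area is at least $|Y|+|U|-\ell(\partial U)$, and its boundary length is at most $\ell(\partial Y)+\ell(\partial U)$. Maximality gives $B(|U|-\ell(\partial U))\leq2\pi\ell(\partial U)$.
\end{proof}

\begin{lem}\label{l:poincare}
It is exponentially likely that every $f\in H^1(X)$ vanishing on $Y$ satisfies $\cD(f)\geq\lambda\|f^\circ\|^2-\eps\|f\|^2$.
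\end{lem}

\begin{proof}
Let $J=\lceil4/\eps\rceil$ and $H_j=2^j\alpha^{-1/2}$ for $1\leq j\leq J$. Assume the conclusion of Theorem~\ref{t:bounded}, with $\eps/(2H_J^2)$ in place of $\delta$. By density we may take $f\in C_c^\infty(X\setminus Y)$, with $\|f\|^2=g$.

Write $f=f_j+u_j$, where $f_j=\max(-H_j,\min(f,H_j))$. The set where $u_j\neq0$ has area at most $\alpha g$. So Lemma~\ref{l:core} and Cheeger's inequality give $\cD(u_j)\geq\lambda\|u_j\|^2$. Theorem~\ref{t:bounded}, applied to $f_j/H_j$, gives $\cD(f_j)\geq\lambda\|f_j^\circ\|^2-\eps g/2$. Moreover
\[
\cD(f)=\cD(f_j)+\cD(u_j),\qquad\|f^\circ\|^2\leq\|f_j^\circ\|^2+\|u_j\|^2+4H_j\int|u_j|.
\]
Since $\sum_jH_j|u_j|\leq2f^2$ pointwise, some $j$ has $H_j\int|u_j|\leq2g/J\leq\eps g/2$. This value of $j$ gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

We assume the conclusion of Lemma~\ref{l:poincare}, and prove the theorem with $3\eps$ in place of $\eps$. If $Y$ is empty, the lemma gives $\lambda_1(X)\geq1/4-2\eps$. Otherwise, let $\omega_1,\omega_2$ be as in \eqref{e:ims} with $Z=Y$. By Lemma~\ref{l:core}, a function $\omega_1f$ can be viewed on either $X$ or $\hat Y$.

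Suppose that $\lambda_k=\lambda_k(X)<1/4-3\eps$. In the span of the constants and the first $k$ non-constant eigenfunctions, the condition $\int\omega_2f=0$ defines a subspace of dimension at least $k$. On it,
\[
\cD(\omega_1f)+(1/4-2\eps)\|\omega_2f\|^2\leq(\lambda_k+\eps)\big(\|\omega_1f\|^2+\|\omega_2f\|^2\big).
\]
Hence $f\mapsto\omega_1f$ is injective there, and $\cD(\omega_1f)\leq(\lambda_k+\eps)\|\omega_1f\|^2$. By the min-max principle, $\hat\lambda_k(Y)\leq\lambda_k+\eps$. In all cases, $\hat\lambda_k(Y)\leq\min(\lambda_k,1/4)+3\eps$.

Conversely, suppose that $\hat\lambda_k(Y)<1/4-\eps$. We argue in the same way on $\hat Y$, where $\omega_2f$ is supported in the funnels. We get a $k$-dimensional space of functions supported in the $R$-neighbourhood of $Y$, with Rayleigh quotient at most $\hat\lambda_k(Y)+\eps$. This neighbourhood has area at most $(2\pi+B\sinh R)\delta g\leq\eps|X|$. So these functions satisfy $\|f^\circ\|^2\geq(1-\eps)\|f\|^2$ on $X$, and
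\[
\lambda_k\leq\frac{\hat\lambda_k(Y)+\eps}{1-\eps}\leq\hat\lambda_k(Y)+2\eps.
\]
In all cases, $\min(\lambda_k,1/4)\leq\hat\lambda_k(Y)+2\eps$.\qed

\subsection{Proof of Theorem \ref{t:tail}}

A complete hyperbolic surface of finite type and Euler characteristic $-m<0$ has at most $m$ eigenvalues in $[0,1/4]$. This is a theorem of Ballmann, Matthiesen and Mondal \cite{BMM}, extending that of Otal and Rosas \cite{OR}. Applied to each component of $\hat Y$, it shows that $\hat\lambda_k(Y)<1/4$ forces $\chi(Y)\geq k$.

Apply Theorem~\ref{t:main} with $\eps<1/4-\lambda$ and $\delta=\alpha$. Outside the exceptional set, each of the events in \eqref{e:tail1} and \eqref{e:tail2} implies that $Y$ is a $B$-tangle with $k\leq\chi(Y)\leq\alpha g$. By \eqref{e:tangleprob}, both events have probability at most $(Ck/g)^k+e^{-cg}$ for large $g$. Since $(k/(ecg))^k\geq e^{-cg}$ for all $k$, the second term is absorbed by increasing $C$. So are the finitely many remaining genera.\qed

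\appendix
\section{Lower bounds}\label{s:lower}

We check that the exponents in Theorems~\ref{t:tail} and~\ref{t:bounded} have the right order.

\begin{prp}
Let $\lambda\in(0,1/4)$. There are $c,C,\delta>0$ such that, for large $g$:
\begin{enumerate}
\item the inequality of Theorem~\ref{t:bounded} fails with probability at least $e^{-Cg}$;
\item $\Pg(\lambda_k\leq\lambda)\geq(c/g)^{k+1}$ for $1\leq k\leq g$.
\end{enumerate}
\end{prp}

\begin{proof}
(1) Let $h=\lfloor g/2\rfloor$. The expected number of geodesics of length at most $1$ separating $X$ into pieces of genus $h$ and $g-h$ is at least $cV_{h,1}V_{g-h,1}/V_g\geq e^{-C'g}$. A surface has at most $3g-3$ of them. If it has one, take $f=\pm1$ on the two sides, interpolated across the collar. Then $\cD(f)=O(1)$ and $\|f^\circ\|^2\geq g$.

(2) Fix a connected topological subsurface with $\chi=k$, one or two boundary curves and connected complement. Fix also a pants decomposition of it. This configuration has at most $C^k$ symmetries. Given a small $\ell_0>0$, the integration formula shows that the expected number of its copies with all curves shorter than $\ell_0$ is at least $c^kW_{2g-2-k}/W_{2g-2}\geq(c'/g)^k$.

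On any surface, the pairs of pants bounded by curves shorter than $\ell_0$ form a graph with at most $2g$ vertices and degrees at most $3$. It has at most $C^kg$ connected subgraphs with $k$ vertices. So a copy exists with probability at least $(c/g)^{k+1}$. Its $k$ pairs of pants and its complement carry $k+1$ disjointly supported functions with Rayleigh quotient $O(\ell_0)$. Hence $\lambda_k\leq\lambda$ if $\ell_0$ is small.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM1} N. Anantharaman and L. Monk, \emph{Friedman--Ramanujan functions in random hyperbolic geometry and application to spectral gaps I}, arXiv:2304.02678.

\bibitem{AM2} N. Anantharaman and L. Monk, \emph{Friedman--Ramanujan functions in random hyperbolic geometry and application to spectral gaps II}, arXiv:2502.12268.

\bibitem{AMM} N. Anantharaman and L. Monk, \emph{A Moebius inversion formula to discard tangled hyperbolic surfaces}, arXiv:2401.01601.

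\bibitem{BS} \'A. Backhausz and B. Szegedy, \emph{On the almost eigenvectors of random regular graphs}, Ann. Probab. 47 (2019).

\bibitem{BMM} W. Ballmann, H. Matthiesen and S. Mondal, \emph{Small eigenvalues of surfaces of finite type}, Compos. Math. 153 (2017).

\bibitem{Bus} P. Buser, \emph{Geometry and Spectra of Compact Riemann Surfaces}, Birkh\"auser, 1992.

\bibitem{CE} J. Chaika and A. Eskin, \emph{Every flat surface is Birkhoff and Oseledets generic in almost every direction}, J. Mod. Dyn. 9 (2015).

\bibitem{CGTV} C.-F. Chen, J. Garza-Vargas, J. A. Tropp and R. van Handel, \emph{A new approach to strong convergence}, arXiv:2405.16026.

\bibitem{Fri} J. Friedman, \emph{A proof of Alon's second eigenvalue conjecture and related problems}, Mem. Amer. Math. Soc. 195 (2008).

\bibitem{FKS} J. Friedman, J. Kahn and E. Szemer\'edi, \emph{On the second eigenvalue of random regular graphs}, Proc. 21st ACM STOC, 1989.

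\bibitem{HMT} W. Hide, D. Macera and J. Thomas, \emph{Spectral gap with polynomial rate for Weil--Petersson random surfaces}, arXiv:2508.14874.

\bibitem{HM} W. Hide and M. Magee, \emph{Near optimal spectral gaps for hyperbolic surfaces}, Ann. of Math. 198 (2023).

\bibitem{KS} H. Kesten and B. P. Stigum, \emph{Additional limit theorems for indecomposable multidimensional Galton--Watson processes}, Ann. Math. Statist. 37 (1966).

\bibitem{LW} M. Lipnowski and A. Wright, \emph{Towards optimal spectral gaps in large genus}, Ann. Probab. 52 (2024).

\bibitem{Mir07} M. Mirzakhani, \emph{Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces}, Invent. Math. 167 (2007).

\bibitem{Mir13} M. Mirzakhani, \emph{Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus}, J. Differential Geom. 94 (2013).

\bibitem{MZ} M. Mirzakhani and P. Zograf, \emph{Towards large genus asymptotics of intersection numbers on moduli spaces of curves}, Geom. Funct. Anal. 25 (2015).

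\bibitem{MT} L. Monk and J. Thomas, \emph{The tangle-free hypothesis on random hyperbolic surfaces}, Int. Math. Res. Not. (2022).

\bibitem{OR} J.-P. Otal and E. Rosas, \emph{Pour toute surface hyperbolique de genre $g$, $\lambda_{2g-2}>1/4$}, Duke Math. J. 150 (2009).

\bibitem{Ram} \emph{Ramanujan hyperbolic surfaces of large genus}, preprint, arXiv:2612.50608.

\bibitem{Wol} S. Wolpert, \emph{On the Weil--Petersson geometry of the moduli space of curves}, Amer. J. Math. 107 (1985).

\bibitem{Wor} N. C. Wormald, \emph{Models of random regular graphs}, in Surveys in Combinatorics 1999, Cambridge University Press.

\bibitem{WX} Y. Wu and Y. Xue, \emph{Random hyperbolic surfaces of large genus have first eigenvalues greater than $\frac3{16}-\epsilon$}, Geom. Funct. Anal. 32 (2022).

\end{thebibliography}

\end{document}
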